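\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\OCT}{\textsc{Odd Cycle Transversal}}

\title{Separability and Odd Cycles:\\ Approximation Schemes for Planar Odd Cycle Transversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Goemans and Williamson [Combinatorica, 1998] gave a constant-factor approximation for vertex-weighted \OCT{} on planar graphs, and Berman and Yaroslavtsev [APPROX 2012] obtained the factor $2.4$. Whether the problem has a polynomial-time approximation scheme has been open, even for unit weights. We prove that it has one for arbitrary weights, and an efficient one for unit weights. Our decomposition resembles the argument by which Fomin, Lokshtanov, Saurabh and Thilikos [SIAM J.\ Comput., 2020] cut instances of separable bidimensional problems into pieces of bounded treewidth. \OCT{} is not bidimensional. We show that a weighted charging argument still applies to the union of a known solution and an unknown optimal one, and that this suffices for dynamic programming.
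\end{abstract}

\noindent{\bf Keywords:} Approximation schemes, Planar graphs, Odd cycle transversal, $T$-joins, Bidimensionality

\section{Introduction}

An \emph{odd cycle transversal} of a graph is a set of vertices whose removal leaves a bipartite graph. \OCT{} asks for such a set of minimum weight. On planar graphs the edge-deletion version is solvable in polynomial time~\cite{Hadlock}, whereas the vertex version is NP-hard~\cite{CNR}. Goemans and Williamson~\cite{GW} gave a primal-dual constant-factor approximation for planar graphs. The best published ratio that we know of is $2.4$, due to Berman and Yaroslavtsev~\cite{BY}.

For many other deletion problems on planar graphs, a polynomial-time approximation scheme (PTAS) follows from bidimensionality theory~\cite{DH}. Fomin, Lokshtanov, Saurabh and Thilikos~\cite[Section~3]{FLST} give a clean form of the underlying decomposition, which they use to obtain linear kernels. If the optimum of a problem is quadratic on grids, then the graph has separators much smaller than the optimum. If the problem is also \emph{separable}, then the optimum splits between the two sides of a separator, up to an error proportional to the size of the separator. Each separator can therefore be charged to the much larger amount of solution that it splits. After $\eps\cdot\OPT$ vertices have been removed, the treewidth is bounded.

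\OCT{} lies outside this theory, because grids are bipartite and so the optimum says nothing about the treewidth. Standard local search does not even give a constant ratio~\cite{LZ}. In this work we show that the problem nevertheless has a PTAS. Throughout, weights are non-negative integers, and running times omit a factor polynomial in their bit length.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex planar graph with vertex weights and $0<\eps\le 1/2$, computes an odd cycle transversal of weight at most $(1+\eps)\OPT$ in time $n^{O(\eps^{-2}\log(1/\eps))}$.
\end{theorem}

For unit weights the scheme can be made efficient.

\begin{theorem}\label{thm:unit}
If all vertices have weight one, the same guarantee can be achieved in time $2^{(1/\eps)^{O(1)}}n^{O(1)}$.
\end{theorem}

\paragraph{Overview of the proof ideas.}
We use the known reformulation of the problem as a node-weighted $T$-join problem in the radial graph~\cite{GW,FHRV}. A clustering step reduces it to instances that come with a \emph{backbone}, a connected set $B$ of moderate weight that contains all terminals.

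Like~\cite{FLST}, we use separability and the charging of separators, but the object whose width is bounded is different. Call a set \emph{dense} if the weight of backbone inside it is more than $q$ times the weight of its neighborhood. We repeatedly cut off an innermost dense set and buy its neighborhood. This costs at most $w(B)/q$ in total.

The resulting pieces can have huge treewidth. Our first technical contribution is a replacement for the parameter-treewidth bound of bidimensionality. In each piece, the weight of the union of $B$ and an optimal solution decays geometrically from one planar layer to the next. Hence some near-optimal solution forms, together with a spanning tree of $B$, a plane graph with boundedly many layers.

The algorithm does not know this plane graph. Our second technical contribution is that it does not need to. A curve that meets the graph in few nodes cuts the tour around the tree into few intervals. Dynamic programming over unions of few intervals of terminals therefore finds an equally good solution.

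For unit weights we follow bidimensionality more literally. Some near-optimal solution stays within bounded distance of a set of $O_\eps(w(B))$ nodes, and grid contractions then bound the treewidth of the relevant part of the graph.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:decomp} contains the combinatorial lemmata and Section~\ref{sec:dp} the dynamic program. Section~\ref{sec:unit} treats unit weights, and Section~\ref{sec:together} constructs backbones and proves both theorems. Section~\ref{sec:concl} concludes.

\paragraph{Related results.}
Planar \OCT{} has a subexponential parameterized algorithm~\cite{LSW} and a deterministic polynomial kernel~\cite{JPL}. Weighted approximation schemes are known for planar \textsc{Feedback Vertex Set}~\cite{CCKMM} and for deletion to bounded treewidth~\cite{FLSZ}; those results use the fact that a solution leaves a graph of bounded treewidth. Le~\cite{Le} recently embedded planar metrics into graphs of logarithmic treewidth. Such embeddings concern sums of distances, while a solution to our problem pays only once for a vertex shared by many paths.

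Several of our ingredients have precedents. Dense regions are split off by Bartal, Gottlieb and Krauthgamer~\cite{BGK} in doubling metrics, and cheap cycles enclosing large weight are used by Fox, Klein and Mozes~\cite{FKM} for planar bisection. Layering goes back to Baker~\cite{Baker} and Klein~\cite{Klein08}. Dynamic programming over intervals of terminals is due to Erickson, Monma and Veinott~\cite{EMV}, and Klein and Marx~\cite{KM} use unions of few segments of a known tour. Lemma~\ref{lem:cluster} is a node-weighted analogue of the prize-collecting clustering of Bateni, Hajiaghayi and Marx~\cite{BHM}. Section~\ref{sec:unit} follows the spanner-and-contraction framework of~\cite{Klein06,Klein08}; the closest earlier use of it is the scheme of Byrka et al.~\cite{BLMSU} for Steiner tree on map graphs.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.}
We speak of the \emph{vertices} of the input graph and the \emph{nodes} of auxiliary graphs. For a node set $U$ of a graph $R$, the set $N(U)$ consists of the nodes outside $U$ that have a neighbor in $U$, and $N[U]=U\cup N(U)$. We call $U$ connected if $R[U]$ is connected. For an edge set $J$, we write $V(J)$ for the set of ends of its edges. Treewidth is denoted by $\tw$.

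Let $H$ be a connected plane graph with at least one edge. Its \emph{radial graph} is the bipartite plane multigraph with a node for each vertex and each face of $H$, and an edge for each corner of a face. Every face of the radial graph contains exactly one edge of $H$ and is bounded by a closed walk of length four.

\paragraph{Joins.}
For $Y\subseteq V(R)$, a \emph{$Y$-join} is an edge set whose nodes of odd degree are exactly those of $Y$. A node set $X$ \emph{supports} $Y$ if $R[X]$ contains a $Y$-join. A tree contains a $Y$-join for every even set $Y$ of its nodes, and joins can be added modulo two. This gives the following.

\begin{observation}\label{obs:join}
A set $X$ supports $Y$ if and only if $Y\subseteq X$ and every component of $R[X]$ contains an even number of nodes of $Y$. If $X_1$ supports $Y_1$ and $X_2$ supports $Y_2$, then $X_1\cup X_2$ supports $Y_1\sd Y_2$.
\end{observation}

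\begin{definition}[{\bf Instance, backbone}]
An \emph{instance} $(R,w,T)$ consists of a connected planar graph $R$, node weights $w$, and a set $T$ of \emph{terminals} of even size. A \emph{solution} is a node set that supports $T$, and $\OPT$ is the least weight of a solution. We write $\OPT(w)$ or $\OPT(T)$ when $w$ or $T$ varies. A \emph{backbone} is a connected set $B\supseteq T$.
\end{definition}

A backbone is a solution, so $\OPT\le w(B)$. The next lemma is well known~\cite{GW,FHRV}. The length of a face is the number of edge sides on its boundary.

\begin{lemma}\label{lem:radial}
Let $G$ be a connected plane graph with at least one edge, and let $R$ be its radial graph with parallel edges merged. Let $F$ be the set of faces of $G$, and $T$ the set of faces of odd length. Then $|T|$ is even, and $X\subseteq V(G)$ is an odd cycle transversal if and only if $X\cup F$ supports $T$.
\end{lemma}

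\begin{proof}
The face lengths sum to $2|E(G)|$, so $|T|$ is even. Two faces of $G$ lie in the same face of $G-X$ exactly when they lie in the same component of $R[X\cup F]$. The length of a face of $G-X$ has the same parity as the total length of the faces of $G$ inside it, because every deleted edge contributes two sides. Finally, a plane graph is bipartite exactly when all its faces have even length.
\end{proof}

\paragraph{Tools from the literature.}
The first tool is a Lagrangian-multiplier-preserving approximation for node-weighted prize-collecting Steiner tree.

\begin{proposition}[\cite{BLM}]\label{prop:lmp}
Let $R$ be a planar graph with non-negative node weights $w$, non-negative node prizes $\pi$, and a root of weight zero. In polynomial time one can find a connected set $F$ containing the root such that
\[
w(F)+3\pi(V(R)\setminus F)\le 3\bigl(w(L)+\pi(V(R)\setminus L)\bigr)
\]
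for every connected set $L$ containing the root.
\end{proposition}

The other three tools are needed only for Theorem~\ref{thm:unit}.

\begin{proposition}[\cite{Klein06}]\label{prop:spanner}
Given a planar graph, $0<\delta<1$, and a node set $S$ that is contained in a subtree with $m$ edges, one can find in polynomial time a connected subgraph with $O(\delta^{-4}m)$ edges that contains $S$ and preserves all distances between nodes of $S$ up to a factor $1+\delta$.
\end{proposition}

\begin{proposition}[\cite{Klein08}]\label{prop:contract}
Given a planar graph with $m$ edges and an integer $p\ge1$, one can find in polynomial time at most $m/p$ edges whose contraction leaves a graph of treewidth $O(p)$.
\end{proposition}

Let $\Gamma_t$ be the grid on $\{1,\dots,t\}^2$ together with all diagonals $(x+1,y)(x,y+1)$ and with edges from $(t,t)$ to all other nodes of the border.

\begin{proposition}[\cite{FGT}]\label{prop:gamma}
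There is a constant $c$ such that every connected planar graph of treewidth greater than $ct$ can be contracted to $\Gamma_t$.
\end{proposition}

\section{Decomposing into sparse pieces}\label{sec:decomp}

We first show that the problem is separable along suitable node sets (Subsection~\ref{sub:sep}). We then show how to find a piece that can pay for its boundary and has no dense set in its interior (Subsection~\ref{sub:dense}). Finally, we bound the depth of a near-optimal solution in such a piece (Subsection~\ref{sub:depth}).

\subsection{Separability}\label{sub:sep}

\begin{definition}[{\bf Fenced graph, solid set}]
A connected planar graph $R$ is \emph{fenced} if $N(U)$ is connected whenever both $U$ and $V(R)\setminus U$ are non-empty and connected. A set $U$ is \emph{solid} if $V(R)\setminus U$ is non-empty and connected. A solid set may itself be empty or disconnected.
\end{definition}

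\begin{lemma}\label{lem:fenced}
Plane triangulations are fenced, and so are all their contractions.
\end{lemma}

\begin{proof}
Suppose that $U$ and its complement are non-empty and connected in a triangulation. The edges between them form a minimal cut, and hence a cycle of the dual. Consecutive edges of this cycle lie on a common triangle, so their ends outside $U$ are equal or adjacent. Thus $N(U)$ is connected.

Now let $\varphi$ map a triangulation onto one of its contractions. Images and preimages of connected sets are connected, and $N(U)=\varphi(N(\varphi^{-1}(U)))$. So the contraction is fenced too.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $R$ be fenced, let $U$ be solid, and let $J_1,J_2$ be $T$-joins. There is a $T$-join that agrees with $J_1$ on the edges with an end in $U$, and with $J_2$ on all other edges outside $R[N(U)]$. In particular, if $X_1$ and $X_2$ are solutions, then so is
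\[
(X_1\cap U)\cup N(U)\cup(X_2\setminus N[U]).
\]
\end{lemma}

\begin{proof}
Let $C$ be a component of $R[U]$. Every other component of $R[U]$ has a neighbor in the connected set $V(R)\setminus U$. So $V(R)\setminus C$ is connected, and hence $N(C)$ is a connected subset of $N(U)$.

Let $F_C$ be the set of edges of $J_1\sd J_2$ that have an end in $C$. All degrees in $J_1\sd J_2$ are even, so the odd-degree nodes of $F_C$ form an even subset of $N(C)$. Choose an edge set $F'_C$ in $R[N(C)]$ with the same odd-degree nodes. Adding $F_C\sd F'_C$ to $J_2$ modulo two, for every $C$, gives the required join.
\end{proof}

\subsection{Dense sets}\label{sub:dense}

Fix an integer $q\ge2$ and a backbone $B$.

\begin{definition}[{\bf Dense set}]
A node set $U$ is \emph{dense} if $w(B\cap U)>q\cdot w(N(U))$. The \emph{interior} of $U$ is $U^\circ=\{v\in U: N[v]\subseteq U\}$.
\end{definition}

\begin{lemma}\label{lem:piece}
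Let $r\in B$, and suppose that $w(r)=0$ and $w(B)>0$. In polynomial time one can find a dense solid set $U$ with $r\notin U$ such that no subset of $U^\circ$ is dense.
\end{lemma}

\begin{proof}
Start with $U=V(R)\setminus\{r\}$, which is dense and solid. For every set $W$,
\[
w(B\cap W)-q\,w(N(W))=\sum_{v\in W}\bigl(w(B\cap\{v\})+q\,w(v)\bigr)-q\,w(N[W]).
\]
Maximizing this over $W\subseteq U^\circ$ is a maximum closure problem, which is solved by one minimum cut computation~\cite{Picard}. If no such $W$ is dense, we stop.

Otherwise take a dense $W\subseteq U^\circ$. Let $C$ be the component of $R-W$ that contains $r$, and put $U'=V(R)\setminus C$. Then $U'$ is solid and avoids $r$. It is dense, because $U'\supseteq W$ and $N(U')\subseteq N(W)$. The set $V(R)\setminus U^\circ=N[V(R)\setminus U]$ is connected, contains $r$ and avoids $W$, so it lies in $C$. Thus $U'\subseteq U^\circ\subsetneq U$. Replace $U$ by $U'$ and repeat.
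\end{proof}

\subsection{A parameter-depth bound}\label{sub:depth}

\begin{definition}[{\bf Shallow graph}]
A connected plane graph $H$ with at least one edge and with a root $r$ is \emph{$d$-shallow} if every face of $H$ has distance at most $2d+1$ from $r$ in the radial graph of $H$.
\end{definition}

We put
\[
d=1+\bigl\lceil(2q+2)\ln\bigl(2q(q+1)\bigr)\bigr\rceil=O(q\log q).
\]

\begin{lemma}\label{lem:depth}
Let $(R,w,T)$ be an instance in which $R$ is fenced, and fix an embedding of $R$. Let $B$ be a backbone with $|B|\ge2$, let $\tau$ be a spanning tree of $R[B]$, and let $r\in B$. Suppose that no subset of $V(R)\setminus N[r]$ is dense. Then there is a $T$-join $J$ such that $\tau\cup J$ is $d$-shallow with root $r$ and
\[
w(V(J))\le\OPT+w(B)/q.
\]
\end{lemma}

\begin{proof}
Let $O$ be an optimal solution, and let $S$ be the plane graph $R[O\cup B]$. The \emph{depth} of a node $v$ of $S$ is the least $j$ for which there is a sequence $r=v_0,\dots,v_j=v$ of nodes of $S$ in which consecutive nodes lie on a common face of $S$. Let $L_j$ be the set of nodes of depth $j$. Let $t_j$ be the total weight of the nodes of depth greater than $j$, so that $t_0\le 2w(B)$.

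For $j\ge1$, let $C_j$ be the component of $R-L_j$ that contains $r$, and put $U_j=V(R)\setminus N[C_j]$. This set is solid and avoids $N[r]$, and $N(U_j)\subseteq N(C_j)\subseteq L_j$. By the hypothesis,
\begin{equation}\label{eq:sparse}
w(B\cap U_j)\le q\,w(L_j).
\end{equation}

\medskip\noindent\emph{Claim:} Every node of $S$ of depth greater than $j$ lies in $U_j$.

\smallskip\noindent\emph{Proof of Claim:} Consider a path of $R$, and two nodes of $S$ that are consecutive among the nodes of $S$ on this path. The subpath between them is an edge of $S$ or runs through one face of $S$. So their depths differ by at most one. Hence every path from $r$ to a node of depth greater than $j$ meets $L_j$. Such a node is therefore not in $C_j$, and it is not in $N(C_j)\subseteq L_j$ either. This proves the claim.

\medskip
By Lemma~\ref{lem:glue}, the set $O_j=(B\cap U_j)\cup N(U_j)\cup(O\setminus N[U_j])$ is a solution. By~\eqref{eq:sparse},
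\begin{equation}\label{eq:swap}
w(O_j)\le w(O)-w(O\cap U_j)+(q+1)\,w(L_j).
\end{equation}
Since $O$ is optimal, $w(O\cap U_j)\le(q+1)w(L_j)$. Together with~\eqref{eq:sparse} and the claim, this gives
\[
t_j\le(2q+1)\,w(L_j)=(2q+1)(t_{j-1}-t_j).
\]
So $t_j\le\bigl(1-\frac1{2q+2}\bigr)t_{j-1}$ for all $j\ge1$, and therefore
\[
w(L_d)\le t_{d-1}\le 2w(B)\,e^{-(d-1)/(2q+2)}\le\frac{w(B)}{q(q+1)}.
\]
By~\eqref{eq:swap}, $w(O_d)\le\OPT+w(B)/q$.

Apply Lemma~\ref{lem:glue} to $U_d$, a $T$-join $J_1$ in $\tau$, and a $T$-join $J_2$ in $R[O]$. From the resulting join, discard the components that avoid $B$; they contain no terminals. We obtain a $T$-join $J$ with $V(J)\subseteq O_d$ such that $H=\tau\cup J$ is a connected subgraph of $S$. An edge of $J$ that is not in $\tau$ has no end in $U_d$. By the claim, both its ends have depth at most $d$.

Every face of $H$ is incident with a node of depth at most $d$. Indeed, if $H$ is a tree, its only face is incident with $r$. Otherwise the boundary of each face contains a cycle, and this cycle has an edge outside $\tau$.

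Finally, let $v$ be a node of $H$ of depth at most $d$, and take a sequence that witnesses its depth. Each face of $S$ lies in a face of $H$. If a node of $S$ is not in $H$, then it lies in one face of $H$ together with all its incident faces of $S$. So after we omit the nodes that are not in $H$, consecutive nodes of the sequence share a face of $H$. Thus $v$ has distance at most $2d$ from $r$ in the radial graph of $H$, and $H$ is $d$-shallow.
\end{proof}

\section{Dynamic programming over intervals}\label{sec:dp}

The join of Lemma~\ref{lem:depth} depends on an optimal solution. The next lemma matches its weight using only the tree $\tau$.

\begin{lemma}\label{lem:dp}
Let $(R,w,T)$ be an $n$-node instance with a fixed embedding. Let $\tau$ be a subtree of $R$ that has at least one edge and contains $T$ and a root $r$, and let $d\ge1$. Suppose that $J$ is a $T$-join such that $\tau\cup J$ is $d$-shallow. Without knowing $J$, one can compute a solution of weight at most $w(V(J))$ in time $n^{O(d)}$.
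\end{lemma}

\begin{proof}
Put $k=2d+2$. The \emph{tour} of $\tau$ is the closed walk around its only face, started at $r$. It traverses each edge twice, and it leaves each node by the edge of $\tau$ that follows the arrival edge in the cyclic order at that node. Order the terminals by their first visits. Assign each terminal to the step of the tour that first reaches it; if $r$ is a terminal, assign it to the first step.

\medskip\noindent\emph{The algorithm.}
A \emph{state} is a pair $(Y,P)$ of node sets such that $|P|\le k$ and $Y=W\sd I$, where $W$ is a union of at most $k+1$ intervals of terminals and $|I|\le k$. There are $n^{O(k)}$ states. An \emph{entry} for $(Y,P)$ is a set $X\supseteq P$ that supports $Y$. Its \emph{value} is $w(X\setminus P)$, so the nodes of $P$ count as already paid for.

Initially, for every edge $uv$ of $R$, the state $(\{u,v\},\{u,v\})$ has the entry $\{u,v\}$. Then we perform $|E(R)|$ rounds. In a round we consider every state $(Y,P)$, and every list of $s\le4$ states $(Y_i,P_i)$ that have entries $X_i$ and satisfy $Y=Y_1\sd\cdots\sd Y_s$. The empty list is allowed. By Observation~\ref{obs:join}, $P\cup X_1\cup\dots\cup X_s$ is an entry for $(Y,P)$. Its value is at most
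\begin{equation}\label{eq:dp}
w\Bigl(\bigcup_iP_i\setminus P\Bigr)+\sum_i w(X_i\setminus P_i).
\end{equation}
For each state we keep an entry of least value found so far. We output the entry of $(T,\emptyset)$. The running time is $n^{O(k)}$.

\medskip\noindent\emph{A decomposition of $H=\tau\cup J$.}
We use the standard tree--cotree construction, as in~\cite{Tamaki}. Take a breadth-first tree of the radial graph of $H$, rooted at $r$. Its depth is at most $2d+2$. The duals of the remaining radial edges form a tree $\mathcal D$ on the faces of the radial graph, that is, on $E(H)$. This tree has maximum degree at most four. Root it so that every node has at most three children.

For $e\in E(H)$, let $E_e$ consist of $e$ and its descendants in $\mathcal D$. If $e$ is not the root, then $E_e$ is the set of edges of $H$ on one side of a fundamental cycle $\gamma_e$ of the breadth-first tree. This cycle has even length at most $4d+5$. So it is a simple closed curve that meets $H$ only in nodes, and in at most $k$ of them.

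Let $\partial_e$ be the set of nodes that are incident both with an edge of $E_e$ and with an edge of $E(H)\setminus E_e$. These nodes lie on $\gamma_e$, so $|\partial_e|\le k$. Put $J_e=J\cap E_e$ and $P_e=V(J_e)\cap\partial_e$, and let $Y_e$ be the set of odd-degree nodes of $J_e$.

\medskip\noindent\emph{Claim:} $(Y_e,P_e)$ is a state.

\smallskip\noindent\emph{Proof of Claim:} For the root of $\mathcal D$ the pair is $(T,\emptyset)$. Let $e$ be any other edge. The tour can switch between $E_e$ and its complement only at a node of $\gamma_e$. At such a node, $\gamma_e$ divides the cyclic order of the edges into two arcs. Each pair of consecutive edges of $\tau$ in this order is used once by the tour, so the tour switches at most twice there. Hence it switches at most $2k$ times in total.

Let $W_e$ be the set of terminals whose assigned step uses an edge of $E_e$. By the above, $W_e$ is a union of at most $k+1$ intervals. Consider a node outside $\partial_e$. If it has no edge in $E_e$, it lies in neither $Y_e$ nor $W_e$. Otherwise all its edges in $H$ lie in $E_e$, and it belongs to each of $Y_e$ and $W_e$ exactly when it is a terminal. Thus $Y_e\sd W_e\subseteq\partial_e$, which proves the claim.

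\medskip\noindent\emph{The value.}
We show by induction on the height $h$ of $e$ in $\mathcal D$ that, after $h+1$ rounds, $(Y_e,P_e)$ has an entry of value at most $w(V(J_e)\setminus P_e)$. Use the list consisting of the states $(Y_c,P_c)$ for the children $c$ of $e$ and, if $e\in J$, the initial state of the edge $e$.

A node of $V(J_c)\setminus P_c$ has all its edges of $H$ in $E_c$. So these sets are pairwise disjoint, and they avoid $P_e$ and every set $P_i$ of the list. They, and the sets $P_i$, are contained in $V(J_e)$. Hence~\eqref{eq:dp} is at most $w(V(J_e)\setminus P_e)$. At the root of $\mathcal D$ this is $w(V(J))$.
\end{proof}

We can now solve instances that come with a backbone. The recursion below changes only the weights, and keeps the graph and the terminals fixed.

\begin{theorem}\label{thm:backbone}
Given an $n$-node instance, a backbone $B$ and an integer $q\ge2$, one can compute a solution of weight at most $\OPT+2w(B)/q$ in time $n^{O(q\log q)}$.
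\end{theorem}

\begin{proof}
We may assume that $T\ne\emptyset$ and $n\ge3$. Choose $r\in T$. Every solution contains $r$, so we may assume that $w(r)=0$.

We may also assume that $R$ is a triangulation. To see this, triangulate $R$, subdivide every added edge, and insert in each face a new node adjacent to all nodes of that face. This gives a triangulation with $O(n)$ nodes that contains $R$ as an induced subgraph. Give every new node weight $w(B)+1$. The optimum does not change, and the lighter of $B$ and the computed solution contains no new node.

We prove the bound for all weight functions with $w(r)=0$, by induction on the number of nodes of positive weight. If $w(B)=0$, return $B$. Otherwise let $U$ be given by Lemma~\ref{lem:piece}. Let $w_1$ agree with $w$ on $U$ and be zero elsewhere. Let $w_2$ be zero on $N[U]$ and agree with $w$ elsewhere. Since $w_1+w_2\le w$,
\begin{equation}\label{eq:split}
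\OPT(w_1)+\OPT(w_2)\le\OPT(w).
\end{equation}

To handle $w_1$, contract the connected set $Q=V(R)\setminus U$ to a node $r'$ of weight zero. Make $r'$ a terminal if $|T\cap Q|$ is odd. By Observation~\ref{obs:join}, a set $X'\subseteq U$ together with $r'$ is a solution of the contracted instance exactly when $X'\cup Q$ is a solution of the original one. So the contracted instance has optimum $\OPT(w_1)$.

The contracted graph is fenced by Lemma~\ref{lem:fenced}. Since $r\in B\cap Q$, the set $(B\cap U)\cup\{r'\}$ is a backbone of it. This backbone has at least two nodes, because $U$ is dense. The nodes outside $N[r']$ are those of $U^\circ$, so no set of them is dense. Lemmata~\ref{lem:depth} and~\ref{lem:dp}, applied with root $r'$, therefore give a solution $X_1$ of the original instance with
\[
w_1(X_1)\le\OPT(w_1)+w(B\cap U)/q.
\]

The set $U$ contains a node of positive weight. So by induction we compute a solution $X_2$ with $w_2(X_2)\le\OPT(w_2)+2w_2(B)/q$. Return
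\[
X=(X_1\cap U)\cup N(U)\cup(X_2\setminus N[U]),
\]
which is a solution by Lemma~\ref{lem:glue}. Density gives $w(N(U))\le w(B\cap U)/q$, and we have $w(B\cap U)+w_2(B)\le w(B)$. With~\eqref{eq:split},
\[
w(X)\le w_1(X_1)+w(N(U))+w_2(X_2)\le\OPT(w)+2w(B)/q.
\]
The recursion makes $O(n)$ calls, each of which takes time $n^{O(q\log q)}$.
\end{proof}

\section{Unit weights}\label{sec:unit}

A \emph{unit instance} is an instance in which $R$ is bipartite, the nodes of one side have weight one, the nodes of the other side have weight zero, and all terminals have weight zero. We call the nodes of weight one \emph{unit nodes}. Distances count edges. We begin with a standard consequence of the theory of grid contractions.

\begin{lemma}\label{lem:radius}
Let $R$ be a connected planar graph, and let $\mathcal P$ be a partition of $V(R)$ into connected sets that induce subgraphs of radius at most $\rho$. Let $R/\mathcal P$ be obtained by contracting these sets. Then $\tw(R)=O\bigl((\rho+1)(\tw(R/\mathcal P)+1)\bigr)$.
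\end{lemma}

\begin{proof}
Suppose that $R$ contracts to $\Gamma_t$. Put $s=2\rho+1$ and $m=\lfloor t/s\rfloor-3$. By Proposition~\ref{prop:gamma}, it suffices to show that $\tw(R/\mathcal P)\ge m-1$, so assume $m\ge1$.

In the square $[2s,(m+1)s]^2$ of $\Gamma_t$, take the $m$ rows and $m$ columns whose indices are multiples of $s$. A path with at most $2\rho$ edges that starts in this square does not reach the border. So it changes each coordinate by less than $s$. Hence no set of $\mathcal P$ meets the preimages of two chosen rows, or of two chosen columns.

In $R/\mathcal P$ the rows therefore give $m$ disjoint connected sets, and so do the columns. Each row meets each column. The unions of one row and one column form a bramble of order at least $m$, and thus $\tw(R/\mathcal P)\ge m-1$~\cite{ST}.
\end{proof}

\begin{theorem}\label{thm:unitbackbone}
Given an $n$-node unit instance, a backbone $B$ and an integer $q\ge2$, one can compute a solution of weight at most $\OPT+2w(B)/q$ in time $2^{q^{O(1)}}n^{O(1)}$.
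\end{theorem}

\begin{proof}
Assume $T\neq\emptyset$. Put $D=39q$, $\delta=1/D$ and $\rho=D+D^2$. Let $B_1$ be the set of unit nodes of $B$, and let $b=|B_1|=w(B)$. Every terminal has a neighbor in $B_1$, and a minimal subtree of $R[B]$ containing $B_1$ has at most $2b$ edges. Apply Proposition~\ref{prop:spanner} to $B_1$. We obtain a connected subgraph $\Sigma$ with $O(D^4b)$ nodes. Let $Y$ be the set of nodes of $R$ at distance at most $\rho$ from $\Sigma$.

\medskip\noindent\emph{Claim:} $Y$ contains a solution of weight at most $(1+76\delta)\OPT$.

\smallskip\noindent\emph{Proof of Claim:} Let $J$ be a $T$-join that is a forest and satisfies $w(V(J))=\OPT$. Call a node \emph{far} if its distance from $B_1$ exceeds $D$. Far nodes are not terminals, so they have even degree in $J$. Let $\beta$ be the sum of $\deg_J(v)-2$ over the far nodes $v$ of $V(J)$.

We first bound $\beta$. Root each tree of $J$ at a leaf, and mark one child edge at every non-leaf node. From each far node $v$, follow each of its $\deg_J(v)-2$ unmarked child edges, and then follow marked edges down to a leaf. This gives $\beta$ paths, which are pairwise disjoint once their first nodes are removed. Each ends at a terminal, so it has at least $D$ edges, and hence at least $D/4$ unit nodes after its first node. Thus $\beta\le4\delta\,\OPT$.

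Pair up the edges of $J$ at every far node. This splits $J$ into edge-disjoint paths whose inner nodes are far and whose ends are not. Paths with fewer than $D^2$ edges lie in $Y$, and we keep them. Consider a path with $\ell\ge D^2$ edges. Replace it by the walk that goes from one end to a nearest node of $B_1$, continues along a shortest path of $\Sigma$ to a node of $B_1$ nearest to the other end, and then goes to that end. This walk lies in $Y$ and has at most
\[
(1+\delta)(\ell+2D)+2D\le(1+7\delta)\ell
\]
edges. So it has at most $(1+7\delta)\ell/2+1$ unit nodes. The kept paths and the new walks, added modulo two, form a $T$-join in $R[Y]$.

A replaced path has at least $\ell/2-1\ge\ell/4$ inner unit nodes. Those of degree two in $J$ lie on no other path, so their weight is saved. A far node of degree $x\ge4$ lies on $x/2\le x-2$ paths, so such nodes occur at most $\beta$ times in total. Let $\Lambda$ be the total length of the replaced paths. Then $\Lambda\le4(\OPT+\beta)\le12\,\OPT$. Since $3.5\delta\ell+2\le6\delta\ell$, the weight increases by at most $6\delta\Lambda+\beta\le76\delta\,\OPT$. This proves the claim.

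\medskip
A breadth-first forest grown from $V(\Sigma)$ partitions $Y$ into \emph{cells}. Each cell has radius at most $\rho$ around a center in $\Sigma$. Contracting the cells of $R[Y]$ gives a simple planar graph $K$ with $O(D^4b)$ edges. Apply Proposition~\ref{prop:contract} to $K$ with a parameter $p$, and let $E^*$ be the resulting edge set. For every edge of $E^*$, choose a path with at most $2\rho+2$ nodes that joins the two centers inside the two cells. Let $Z$ be the set of nodes on these paths. For a suitable $p=O(D^7)$ we have $|Z|\le\delta b$.

Contract the edges of these paths in $R[Y]$, and call the result $R^*$. Give each contracted node weight zero, and make it a terminal if it contains an odd number of terminals. Merging the cells along $E^*$ gives a partition of $R^*$ into connected sets of radius at most $\rho$, and its quotient is $K/E^*$. By Lemma~\ref{lem:radius}, $\tw(R^*)=O(\rho p)=q^{O(1)}$.

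We solve the instance on $R^*$ exactly in time $2^{q^{O(1)}}n^{O(1)}$. This is standard dynamic programming over a tree decomposition: for each node of a bag, record whether it is used and the parity of its degree so far. The uncontracted nodes of this solution, together with $Z$, form a solution in $R$. By the claim, its weight is at most
\[
(1+76\delta)\OPT+\delta b\le\OPT+77\delta b\le\OPT+2b/q.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:together}

A connected set containing all terminals may be far heavier than $\OPT$. It remains to split the terminals into groups that have light backbones.

\begin{lemma}\label{lem:cluster}
Given an instance $(R,w,T)$, a solution $A$ and an integer $K\ge1$, one can compute in polynomial time a partition of $T$ into possibly empty sets $T_1,\dots,T_m$ of even size, and connected sets $B_g\supseteq T_g$, such that
\[
\sum_g w(B_g)\le(3K+1)\,w(A)
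\qquad\text{and}\qquad
\sum_g\OPT(T_g)\le\Bigl(1+\frac2K\Bigr)\OPT(T).
\]
\end{lemma}

\begin{proof}
Call the components of $R[A]$ \emph{parts}. Every terminal lies in a part, and every part contains an even number of terminals. We assign the parts to phases $g=1,2,\dots$, and let $T_g$ be the set of terminals in the parts of phase $g$.

Phase $g$ starts by assigning one unassigned part to $g$. This part is the initial $B_g$, and one of its nodes is the root. The phase then repeats the following step.
\begin{itemize}
\item Let $w'$ be zero on $B_g$ and on all unassigned parts, and equal to $w$ elsewhere. For each unassigned part $P$, put a prize $Kw(P)$ on one node of $P$. All other prizes $\pi$ are zero.
\item Compute $F$ by Proposition~\ref{prop:lmp} for $w'$ and $\pi$. If $w'(F)\ge3\pi(F)$, end the phase. Otherwise add $F$ and all unassigned parts that meet $F$ to $B_g$, and assign these parts to $g$.
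\end{itemize}
A step that does not end the phase assigns at least one part. It increases $w(B_g)$ by at most $3K+1$ times the weight of the newly assigned parts. This gives the running time and the first inequality.

Proposition~\ref{prop:lmp} can be rewritten as $w'(F)-3\pi(F)\le3(w'(L)-\pi(L))$. Let $L$ be a connected set that meets $B_g$, and apply this to $L\cup B_g$ in the last step of phase $g$. We obtain
\begin{equation}\label{eq:stop}
\pi(L)\le w'(L).
\end{equation}

Let $O$ be an optimal solution, and let $L$ be a component of $R[O\cup A]$ that contains a part. Let $g$ be the first phase to which a part in $L$ is assigned. Call the parts in $L$ from later phases \emph{late}. At the end of phase $g$, the late parts are unassigned, and $w'$ vanishes on every part in $L$. So~\eqref{eq:stop} gives
\[
K\sum_{P\text{ late}}w(P)\le w(L\setminus A)\le w(O\cap L).
\]

The set $O\cap L$ supports $T\cap L$, and each part $P$ supports $T\cap P$. By Observation~\ref{obs:join}, the union of $O\cap L$ and the late parts supports $T_g\cap L$. We use this union for $T_g$, and we use each late part once more for the terminals that it contains. These sets have total weight at most $(1+2/K)\,w(O\cap L)$. Taking unions over all $L$ gives a solution for every $T_g$, and the second inequality follows.
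\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:unit}]
We treat the components of the input graph separately and ignore isolated vertices. Lemma~\ref{lem:radial}, with weight zero on the faces, gives an equivalent instance $(R,w,T)$ with $O(n)$ nodes. For unit vertex weights it is a unit instance.

Put $\eta=\eps/4$, $K=\lceil4/\eta\rceil$ and $q=\lceil(12K+4)/\eta\rceil=O(\eps^{-2})$. Given a solution $A$, apply Lemma~\ref{lem:cluster}. Then apply Theorem~\ref{thm:backbone} to each instance $(R,w,T_g)$ with backbone $B_g$. For a unit instance, use Theorem~\ref{thm:unitbackbone} instead. By Observation~\ref{obs:join}, the union $A'$ of the computed sets supports $T$. Since $\OPT\le w(A)$,
\[
w(A')\le\Bigl(1+\frac2K\Bigr)\OPT+\frac{2(3K+1)}q\,w(A)\le\OPT+\eta\,w(A).
\]

Start with $A=V(R)$ and repeat this step $i$ times. The resulting weight is at most
\[
\frac{\OPT}{1-\eta}+\eta^iw(V(R))\le\Bigl(1+\frac\eps2\Bigr)\OPT+\eta^iw(V(R)).
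\]
For some $i=O(\log(2+w(V(R))/\eps))$, the last term is less than $\eps/2$. If $\OPT\ge1$, the weight is then at most $(1+\eps)\OPT$. If $\OPT=0$, the weight is an integer less than one, and so it is zero. The running times follow from Theorems~\ref{thm:backbone} and~\ref{thm:unitbackbone}.
\end{proof}

\section{Conclusion}\label{sec:concl}

We close with the scope of the proof, its running time, and two questions.

\medskip\noindent\textbf{Scope.}
The proof of Theorem~\ref{thm:main} uses odd cycles only through Lemma~\ref{lem:radial}. It therefore gives a PTAS for the node-weighted $T$-join problem in all planar graphs. Lemma~\ref{lem:radial} also holds for signed graphs, if the length of a face counts only the sides of negative edges. So both theorems extend to deleting vertices from a signed planar graph to make it balanced.

\medskip\noindent\textbf{Running time.}
The exponent in Theorem~\ref{thm:main} depends on $\eps$ only through Lemma~\ref{lem:dp}, which enumerates the ends of the intervals and the nodes on a separating curve. We have not tried to optimize the dependence on $\eps$ in Theorem~\ref{thm:unit}.

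\medskip\noindent\textbf{Open questions.}
Does weighted planar \OCT{} have a scheme with running time $f(\eps)n^{O(1)}$? Does the problem have a PTAS on every proper minor-closed class? Lemma~\ref{lem:piece} holds in all connected graphs, but the passage to joins and the order of the terminals both depend on the planar embedding.

\end{document}
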